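\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sP}{\mathscr{P}}

\title[Congruence counting for relatively Anosov groups]
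{Uniform congruence counting for relatively Anosov thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a thin group of integer matrices. To run the affine sieve in norm balls, one has to count the elements of $\Gamma$ in residue classes with a power saving error term which is uniform in the modulus. For geometrically finite subgroups of $\SO(n,1)$, this comes from the generalizations of Selberg's $\frac{3}{16}$ theorem begun by Bourgain--Gamburd--Sarnak and recently completed by Sarkar. We solve the problem for relatively Anosov groups in any rank, with no condition on the critical exponent. Examples include integral Hitchin groups and the monodromy group of the mirror quintic. We deduce sieve bounds of the expected order and a uniform pole-free half plane for Poincar\'e series. Cusps force the coding to have infinitely many letters. Following an idea of Sarkar, we obtain expansion from finitely many return trajectories.
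\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
For an arithmetic lattice, the number of elements of norm at most $T$ is known with a power saving error term by the work of Duke--Rudnick--Sarnak \cite{DRS93}. Selberg's $\frac{3}{16}$ theorem and its extensions make the saving \emph{uniform} over cosets of congruence subgroups. This uniformity is the input needed to sieve for almost prime values of polynomials in norm balls, as in Nevo--Sarnak \cite{NS10}.

A \emph{thin} group, i.e., a Zariski dense subgroup of infinite index in an arithmetic lattice, can be sieved in great generality if its elements are ordered combinatorially \cite{BGS10,SGS13}. Ordering by norm is harder. Bourgain--Gamburd--Sarnak \cite{BGS11} obtained the uniform count for finitely generated subgroups of $\SL_2(\Z)$ with critical exponent greater than $\frac12$. Smaller exponents were treated by Oh--Winter \cite{OW16}, and semigroups by Magee--Oh--Winter \cite{MOW19}. For geometrically finite subgroups of $\SO(n,1)$, Mohammadi--Oh \cite{MO15} derived the count from uniform exponential mixing and proved the latter for large critical exponents (see also \cite{EO21}). The remaining exponents are due to Sarkar, first without cusps \cite{Sar22} and then with cusps \cite{Sar26}.

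In higher rank, the counterparts of convex cocompact and geometrically finite groups are the Anosov and \emph{relatively Anosov} groups. Asymptotics in norm balls were found by Quint \cite{Qui05} for Schottky groups and by Sambarino \cite{Sam14} for Anosov groups. For a fixed Anosov group, Chow--Sarkar \cite{CS24} and Delarue--Monclair--Sanders \cite{DMS25} proved exponential mixing of the associated flows. In the presence of cusps, mixing and counting theorems without a rate are due to Kim--Oh \cite{KO25} and Blayac--Canary--Zhu--Zimmer \cite{BCZZ24}. To our knowledge, two problems have remained open: uniformity in the congruence level, even without cusps, and a power saving in the presence of cusps, even at level one. We settle both for counting in norm balls.

\subsection{Main theorem for thin groups}
Let $\bG<\SL_\ell$ be a connected, simply connected, semisimple algebraic group over $\Q$, and let $\Gamma<\bG(\Z)$ be Zariski dense. Let $\varpi:\bG(\R)\to\SL_d(\R)$ be an irreducible algebraic representation with compact kernel, and suppose that $\varpi|_\Gamma$ is relatively Anosov (Definition~\ref{def:Anosov}). We call this the \emph{arithmetic setting}. Write $\|\gamma\|$ for the Frobenius norm of $\varpi(\gamma)$, and let $\delta\in(0,\infty)$ be the abscissa of convergence of
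\[
\sP(s)=\sum_{\gamma\in\Gamma}\|\gamma\|^{-s}.
\]
Let $\Gamma_q$ be the kernel of reduction modulo $q$ on $\Gamma$. We call $q$ \emph{admissible} if it is square-free; when $\bG$ is absolutely almost simple, we call every $q$ admissible.

\begin{theorem}\label{thm:Main}
In the arithmetic setting, there exist $c_\Gamma,\eta,C>0$ and $q_0\in\mathbb N$ such that for all admissible $q$ coprime to $q_0$, $\gamma_0\in\Gamma$, and $T\ge1$, we have
\[
\left|\#\{\gamma\in\gamma_0\Gamma_q:\|\gamma\|\le T\}-\frac{c_\Gamma T^\delta}{[\Gamma:\Gamma_q]}\right|\le CT^{\delta-\eta}.
\]
\end{theorem}

\begin{remark}
The theorem applies to the Zariski dense Hitchin subgroups of $\SL_3(\Z)$ from \cite{LRT11}. It applies to the monodromy group of the mirror quintic in $\operatorname{Sp}_4(\Z)$, which is thin by Brav--Thomas \cite{BT14} and relatively Anosov by Filip \cite{Fil21}. It also applies when $\bG(\R)$ is any simple group of rank one, $\Gamma$ is geometrically finite, and $\varpi$ is proximal \cite{ZZ24}. We make no claim about thin groups which are not relatively Anosov.
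\end{remark}

\subsection{Main theorem without arithmetic}
At level one, integrality plays no role. Recall that a representation is \emph{strongly irreducible} if its restriction to every finite index subgroup is irreducible.

\begin{theorem}\label{thm:LevelOne}
Let $\varpi:\Gamma\to\SL_d(\R)$ be any strongly irreducible relatively Anosov representation. There exist $c_\Gamma,\eta>0$ such that
\[
\#\{\gamma\in\Gamma:\|\gamma\|\le T\}=c_\Gamma T^\delta+O(T^{\delta-\eta}).
\]
\end{theorem}

\subsection{Applications to affine sieve and pole-free regions}
The first application extends the sieve bounds of \cite{BGS11} to higher rank.

\begin{theorem}\label{thm:Sieve}
In the arithmetic setting, let $f=f_1\cdots f_r$, where the $f_i$ are integer polynomials in the matrix entries which are irreducible and pairwise non-proportional in $\overline{\Q}[\bG]$. There exists $R\in\mathbb N$ such that for all large $T$, we have
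\begin{align*}
\#\{\gamma\in\Gamma:\|\gamma\|\le T,\ \text{every $|f_i(\gamma)|$ is prime}\}&\ll \frac{T^\delta}{(\log T)^r},\\
\#\{\gamma\in\Gamma:\|\gamma\|\le T,\ \text{at most $R$ primes divide $f(\gamma)$}\}&\gg \frac{T^\delta}{(\log T)^r}.
\end{align*}
\end{theorem}

In rank one, Selberg's theorem can be read as a statement about the poles of Poincar\'e series. In that form it holds in our setting.

\begin{theorem}\label{thm:Poles}
In the arithmetic setting, there exist $\eta>0$ and $q_0\in\mathbb N$ such that for all admissible $q$ coprime to $q_0$ and $\gamma_0\in\Gamma$, the series $\sum_{\gamma\in\gamma_0\Gamma_q}\|\gamma\|^{-s}$ extends holomorphically to $\Re s>\delta-\eta$, apart from a simple pole at $\delta$.
\end{theorem}

\subsection{Proof outline and organization}
Expansion theorems concern finite generating sets, whereas a group with cusps is coded by infinitely many letters. Sarkar \cite{Sar26} resolved this for $\SO(n,1)$. He showed that the differences of trajectories of equal length generate a Zariski dense group, the \emph{return trajectory subgroup}, and then kept only finitely many of them. This is the idea we take up. Since we have neither a conformal boundary map nor a transitive coding, the surrounding argument is different.

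\begin{itemize}
\item Sections~\ref{sec:Prelim} and~\ref{sec:Symbolic} set up the coding, which is Dussaule's automaton \cite{Dus22}. The size of a cylinder is measured by the ratio of the two largest singular values of its word.
\item In Section~\ref{sec:Operators}, we define congruence transfer operators on finite words, as Lalley \cite{Lal89} did in the untwisted case. We state two spectral bounds and deduce all the theorems above. Section~\ref{sec:Reduction} reduces both bounds to showing that finitely many summands are often not parallel.
\item In Section~\ref{sec:Return}, we prove that the return trajectory subgroup of every component of maximal growth is Zariski dense. A component which missed a pattern would give $\sP$ a double pole. For related properties of automata of hyperbolic groups, see \cite{CF10,GMM18}.
\item Section~\ref{sec:Expansion} treats low frequencies. We remove the oscillating phases by taking commutators, so that no $L^2$-flattening lemma is needed (cf.\ \cite{Soa21} for Schottky surfaces).
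\item Sections~\ref{sec:LNIC} and~\ref{sec:Dolgopyat} treat high frequencies by Dolgopyat's method \cite{Dol98}. Working with cylinders is due to Stoyanov \cite{Sto11}, and the method's indifference to a unitary twist was observed in \cite{OW16}. The use of large deviations follows Tsujii--Zhang \cite{TZ23} and Li--Pan--Sarkar \cite{LPS25}. Non-integrability comes down to a statement about $2\times2$ minors.
\end{itemize}

\section{Preliminaries}\label{sec:Prelim}
\subsection{Relatively Anosov representations}
Let $\Gamma$ be a non-elementary finitely generated group which is hyperbolic relative to a finite, possibly empty, collection $\mathcal P$ of infinite finitely generated subgroups. Fix a finite symmetric generating set $S$ which contains generators of each $P\in\mathcal P$. Let $X\supset\Gamma$ be the cusp space of Groves--Manning \cite{GM08}. It is a proper hyperbolic space, and we write $(x|y)_z$ for its Gromov product.

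A \emph{relative geodesic} is a geodesic in the Cayley graph of $\Gamma$ with respect to $S\cup\bigcup_{P\in\mathcal P}P$. Its length is at most the distance in $X$ between its endpoints. Its vertices track the part of a geodesic of $X$ which lies outside the horoballs. We use this standard fact in the following form (see \cite[\S7]{Bow12}, \cite[\S3]{GM08}, and \cite[\S\S7--8]{Hru10}).

\begin{lemma}\label{lem:Tracking}
Let $\gamma_0,\dots,\gamma_k$ be the vertices of a relative geodesic.
\begin{enumerate}
\item We have $(\gamma_0|\gamma_k)_{\gamma_i}\ll1$ for all $i$.
\item If $\gamma\in\Gamma$ and $(\gamma_0|\gamma_k)_\gamma\le R$, then $\dist(\gamma,\gamma_i)\ll_R1$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{definition}[Relatively Anosov]\label{def:Anosov}
A representation $\varpi:\Gamma\to\SL_d(\R)$ is \emph{relatively Anosov} if there are continuous equivariant maps $\xi$ and $\xi^*$ from $\partial X$ to the lines and the hyperplanes of $\R^d$, respectively, such that:
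\begin{enumerate}
\item $\xi(x)\subset\xi^*(y)$ if and only if $x=y$;
\item if $\gamma_k\to x$ and $\gamma_k^{-1}\to y$, then every limit point of $\varpi(\gamma_k)/\|\gamma_k\|$ has image $\xi(x)$ and kernel $\xi^*(y)$.
\end{enumerate}
\end{definition}

This is the relatively $P_1$-Anosov condition of \cite{ZZ22}. For the rest of the paper, $\varpi$ is relatively Anosov and strongly irreducible, and we drop it from the notation. In the arithmetic setting, strong irreducibility follows from Zariski density. Define
\[
\tau(g)=\|{\wedge^2g}\|/\|g\|^2\le1\qquad\text{for all $g\in\SL_d(\R)$}.
\]
It is comparable to the second singular value of $g$ divided by the first.

\begin{theorem}[{\cite{ZZ22,CZZ25}}]\label{thm:Facts}
The following holds.
\begin{enumerate}
\item There exists $\theta\in(0,1)$ such that $\tau(\gamma)\ll\theta^{\dist(1,\gamma)}$ for all $\gamma\in\Gamma$.
\item For all $P\in\mathcal P$, the abscissa of convergence of $\sum_{\gamma\in P}\|\gamma\|^{-s}$ is less than $\delta$.
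\end{enumerate}
\end{theorem}

The operator norm of $\wedge^2h^{-1}$ is at most $\|h\|^{d-2}$, and hence
\begin{equation}\label{eq:TauLower}
\tau(gh)\ge\tau(g)\|h\|^{-d}\qquad\text{for all $g,h\in\SL_d(\R)$}.
\end{equation}
Together with Theorem~\ref{thm:Facts}(1) and $\|\gamma\|\ge\sqrt d$, this gives $1+\dist(1,\gamma)\ll\log\|\gamma\|$.

\subsection{Norms of products}
\begin{lemma}\label{lem:Aligned}
On any set of pairs $(u,v)\in\Gamma^2$, we have $\|uv\|\gg\|u\|\|v\|$ if and only if $(1|uv)_u\ll1$.
\end{lemma}

\begin{proof}
It suffices to show that every sequence of pairs has a subsequence along which the two conditions both hold or both fail in the limit. If $u_k$ or $v_k$ has a bounded subsequence, both hold there. Otherwise, we may assume that $u_k^{-1}\to y$ and $v_k\to x$, and that the normalized matrices converge to a matrix with kernel $\xi^*(y)$ and one with image $\xi(x)$, respectively. The product of these limits vanishes if and only if $x=y$. This happens if and only if $(u_k^{-1}|v_k)_1=(1|u_kv_k)_{u_k}\to\infty$.
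\end{proof}

\begin{lemma}\label{lem:Extension}
There is a finite set $F\subset\Gamma$ such that $\max_{f\in F}\|ufv\|\gg\|u\|\|v\|$ for all $u,v\in\Gamma$.
\end{lemma}

\begin{proof}
Take $F$ with the same linear span as $\Gamma$. By irreducibility, $uFv\ne\{0\}$ for all nonzero matrices $u$ and $v$. Now use compactness of the unit sphere.
\end{proof}

\begin{lemma}\label{lem:SimplePole}
We have $\sP(\sigma)\ll(\sigma-\delta)^{-1}$ for all $\sigma\in(\delta,\delta+1]$.
\end{lemma}

\begin{proof}
Send $(u,v)$ to $\gamma=ufv$ with $f$ given by Lemma~\ref{lem:Extension}. By Lemma~\ref{lem:Aligned}, $u$ lies within bounded distance of a geodesic from $1$ to $\gamma$. So $\gamma$ has $O(\log\|\gamma\|)$ preimages, and $\sP(\sigma)^2\ll-\sP'(\sigma)$. Thus $(1/\sP)'\gg1$, and we integrate.
\end{proof}

\subsection{Expansion}
In the arithmetic setting, let $\rho_q$ be the representation of $\Gamma$ on the mean zero functions in $L^2(\Gamma/\Gamma_q)$. The next theorem combines strong approximation \cite{Wei84,Nor87} with the expansion theorems of Golsefidy--Varj\'u \cite[Theorem 1]{GV12} and He--de Saxc\'e \cite[Theorem 6.1]{HdS22}.

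\begin{theorem}\label{thm:Expansion}
Let $\Sigma\subset\Gamma$ be a finite set which generates a Zariski dense subgroup of $\bG$. There exist $q_0\in\mathbb N$ and $\kappa_0>0$ such that for all admissible $q$ coprime to $q_0$, we have $\Gamma/\Gamma_q=\bG(\Z/q\Z)$ and $\max_{\gamma\in\Sigma}|\rho_q(\gamma)z-z|\ge\kappa_0$ for all unit vectors $z$.
\end{theorem}

\section{Symbolic model}\label{sec:Symbolic}
\subsection{The automaton}
We use the following coding, which is Cannon's when $\mathcal P$ is empty.

\begin{proposition}[{\cite[\S4]{Dus22}}]\label{prop:Coding}
There is a directed graph with finitely many vertices, a start vertex from which all others can be reached, and countably many edges labeled by elements of $S\cup\bigcup_{P\in\mathcal P}P$, such that:
\begin{enumerate}
\item the labels along any path spell a relative geodesic;
\item multiplying labels is a bijection from the paths issuing from the start vertex to $\Gamma$.
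\end{enumerate}
\end{proposition}

Paths are finite, and there is an empty path at each vertex. We write $|w|$ for the length of a path $w$, and we also write $w$ for the product of its labels. Concatenations are always assumed to be paths. By~(2), distinct paths with the same initial vertex give distinct elements of $\Gamma$. So by Theorem~\ref{thm:Facts}(2), we can fix $\lambda\in(0,\delta/4)$ with $\lambda\le1$ such that
\begin{equation}\label{eq:Tail}
\sum_{\text{edges }e}\|e\|^{3\lambda-\delta}<\infty.
\end{equation}
From now on, we write
\[
s=\sigma+ib,\qquad|\sigma-\delta|\le\lambda,\qquad B=\max\{1,|b|\}.
\]
Constants never depend on $s$, on $q$, or on the unitary representations below. Define the \emph{cross ratio} of paths by
\[
\Delta(v,v';w;x,x')=\log\frac{\|vwx\|\,\|v'wx'\|}{\|vwx'\|\,\|v'wx\|}.
\]

\begin{lemma}\label{lem:Paths}
There exists $C_0\ge1$ such that for all paths, we have:
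\begin{enumerate}
\item $\|vw\|\asymp\|v\|\|w\|$;
\item $\tau(vw)\ll\theta^{|v|}\tau(w)$ and $\tau(wv)\ll\theta^{|v|}\tau(w)$;
\item $|\Delta(v,v';w;x,x')|\le C_0\tau(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property~(1) follows from Lemmas~\ref{lem:Tracking}(1) and~\ref{lem:Aligned}. It gives $\tau(vw)\ll\tau(v)\tau(w)$, and then (2) follows from Theorem~\ref{thm:Facts}(1).

By~(1), $\Delta$ is bounded, so for~(3) we may assume that $\tau(w)$ is small. There is a rank one matrix $w_0$ with $\|w-w_0\|\ll\tau(w)\|w\|$. By~(1), we have $\|vw_0x\|=\|vwx\|(1+O(\tau(w)))$. But $\|vw_0x\|$ is a function of $v$ times a function of $x$, so the cross ratio formed with $w_0$ vanishes.
\end{proof}

\subsection{Components}
A \emph{component} is a strongly connected component of the graph which contains an edge. For vertices $p,p'$ of a component $\cC$, let $S_k(p,p')$ be the sum of $\|w\|^{-\sigma}$ over the paths of length $k$ from $p$ to $p'$. Let $S_k=\sum_{p,p'\in\cC}S_k(p,p')$.

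\begin{lemma}\label{lem:Pressure}
There is a convex function $P_\cC$ on $(\delta-3\lambda,\infty)$ such that $S_k(p,p')\asymp e^{kP_\cC(\sigma)}$ whenever $S_k(p,p')\ne0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Paths}(1) and \eqref{eq:Tail}, we have $S_{k+l}\ll S_kS_l<\infty$. So $P_\cC=\lim\frac1k\log S_k$ exists and $S_k\gg e^{kP_\cC}$. It is convex by H\"older's inequality. Concatenating loops gives $S_k(p,p)^j\le S_{jk}$, and hence $S_k(p,p)\le e^{kP_\cC}$. In particular, $P_\cC$ is finite.

Apart from finitely many short ones, the lengths of paths from $p$ to $p'$ fill a residue class modulo the period of $\cC$. So there exists $k_1$ with the following property. If $k\ge k_1$ and $S_k(p,p')\ne0$, then every path in $\cC$ of length $k-k_1$ extends to a path of length $k$ from $p$ to $p'$ by adding a prefix and a suffix from a fixed finite set. Thus $S_k(p,p')\gg S_{k-k_1}$, which gives the lower bound. Taking $p=p'$ and using $S_{k+1}\ll S_k$ gives the upper bound.
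\end{proof}

Since $\sP(\sigma)<\infty$ for $\sigma>\delta$, we have $P_\cC(\delta)\le0$. We call $\cC$ \emph{maximal} if $P_\cC(\delta)=0$. Every path consists of boundedly many paths inside components and boundedly many other edges. Hence a maximal component exists, for otherwise $\sP$ would converge to the left of $\delta$. Convex functions are locally Lipschitz, so a maximal component satisfies
\begin{equation}\label{eq:Maximal}
\sum_{w\text{ in }\cC}\|w\|^{-\sigma}\gg(\sigma-\delta)^{-1}\qquad\text{for $\sigma>\delta$}.
\end{equation}

\section{Congruence transfer operators}\label{sec:Operators}
Let $\rho$ be a unitary representation of $\Gamma$ on a Hilbert space with norm $|\cdot|$. For a function $H$ from the set of paths to this space, define the pointwise Lipschitz constant
\[
\Lip(H)(x)=\sup\{|H(x)-H(x')|/\tau(w):x=wy,\ x'=wy'\}.
\]
Here $w$ may be empty, but $x$ and $x'$ have the same initial vertex. Let $\cB$ be the Banach space with norm $\sup|H|+\sup\Lip(H)$. Put $\omega_s(v,x)=(\|vx\|/\|x\|)^{-s}$.

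\begin{definition}[Congruence transfer operator]
The operator $\cL_{s,\rho}$ on $\cB$ is given, together with its powers, by
\[
\cL_{s,\rho}^kH(x)=\sum_{|v|=k}\omega_s(v,x)\rho(v)^{-1}H(vx).
\]
For a component $\cC$, we obtain $\cM_{s,\rho}$ by restricting to paths $x$ with initial vertex in $\cC$ and summing only over paths $v$ in $\cC$. We omit $\rho$ when it is the trivial character.
\end{definition}

\begin{lemma}\label{lem:LY}
There exists $C_1\ge1$ such that for all $k\in\mathbb N$, we have pointwise
\[
\Lip(\cM_{s,\rho}^kH)\le C_1B\,\cM_\sigma^k|H|+C_1\theta^k\cM_\sigma^k\Lip(H).
\]
The same holds for $\cL_{s,\rho}$.
\end{lemma}

\begin{proof}
Let $x=wy$ and $x'=wy'$. Lemma~\ref{lem:Paths}(3) with $v'$ empty gives $\omega_\sigma(v,x')\ll\omega_\sigma(v,x)$ and $|\omega_s(v,x)-\omega_s(v,x')|\ll B\tau(w)\omega_\sigma(v,x)$. Lemma~\ref{lem:Paths}(2) gives $|H(vx)-H(vx')|\ll\theta^k\tau(w)\Lip(H)(vx)$. Now sum over $v$.
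\end{proof}

Since $\omega_\sigma(v,x)\asymp\|v\|^{-\sigma}$, these operators are holomorphic in $s$ and satisfy
\begin{equation}\label{eq:Trivial}
\|\cL_{s,\rho}\|\ll B,\qquad\|\cM_{s,\rho}^k\|\ll Be^{kP_\cC(\sigma)}.
\end{equation}
For a maximal component, the next two theorems improve on this at low and at high frequencies, respectively.

\begin{theorem}\label{thm:Low}
In the arithmetic setting, let $\cC$ be maximal. There exist $\epsilon,\eta,C>0$ and $q_0\in\mathbb N$ such that for $|\sigma-\delta|\le\epsilon$, $|b|\le1$, admissible $q$ coprime to $q_0$, and $k\in\mathbb N$, we have $\|\cM_{s,\rho_q}^k\|\le Ce^{-\eta k}$.
\end{theorem}

\begin{theorem}\label{thm:High}
Let $\cC$ be maximal and $b_0\in(0,1]$. There exist $\epsilon,\eta,C>0$ such that for $|\sigma-\delta|\le\epsilon$, $|b|\ge b_0$, all unitary representations $\rho$, and $k\in\mathbb N$, we have $\|\cM_{s,\rho}^k\|\le CB^Ce^{-\eta k}$.
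\end{theorem}

\subsection{Proofs of Theorems~\ref{thm:Main}--\ref{thm:Poles}}
We assume the two spectral bounds.

\emph{Step 1: Twisted Poincar\'e series.} Let $\sP(s,\rho)=\sum_\gamma\|\gamma\|^{-s}\rho(\gamma)^{-1}$. For a vector $z$, let $H_z$ equal $z$ on the paths issuing from the start vertex and $0$ elsewhere. For $\sigma>\delta$, Proposition~\ref{prop:Coding} gives
\[
\sP(s,\rho)z=d^{-s/2}\sum_{x\text{ empty}}\bigl((1-\cL_{s,\rho})^{-1}H_z\bigr)(x).
\]
Decompose $\cB$ according to the initial vertex. Then $\cL_{s,\rho}$ is block triangular, and its nonzero diagonal blocks are the operators $\cM_{s,\rho}$. So $(1-\cL_{s,\rho})^{-1}$ is a fixed polynomial in the off-diagonal blocks and the $(1-\cM_{s,\rho})^{-1}$. We apply \eqref{eq:Trivial} to the components which are not maximal, and Theorems~\ref{thm:Low} and~\ref{thm:High} to the others. For some $\epsilon,C>0$, it follows that $\sP(s,\rho_q)$ is holomorphic and $O(B^C)$ on $\Re s>\delta-\epsilon$, uniformly in $q$.

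\emph{Step 2: The pole.} For $\rho$ trivial, consider the operator $H\mapsto\sum_v\omega_\delta(v,\cdot)H(v)$, where $v$ runs over the paths of length $k$ in $\cC$. It is an absolutely convergent sum of rank one operators, hence compact. By the proof of Lemma~\ref{lem:LY}, it differs from $\cM_\delta^k$ by $O(\theta^k)$. So $\cM_\delta$ has essential spectral radius at most $\theta$. By the analytic Fredholm theorem, $\sP$ is meromorphic on a disc about $\delta$, which we shrink so that it contains no other pole. By Lemma~\ref{lem:SimplePole} and \eqref{eq:Maximal}, $\delta$ is a simple pole with positive residue, which we call $\delta c_\Gamma$. Now apply Theorem~\ref{thm:High} with $b_0$ less than half the radius of the disc. After decreasing $\epsilon$, the function $\sP(s)-\delta c_\Gamma/(s-\delta)$ is holomorphic and $O(B^C)$ on $\Re s>\delta-\epsilon$.

\emph{Step 3: Counting.} The series $\sum_{\gamma\in\gamma_0\Gamma_q}\|\gamma\|^{-s}$ equals $\sP(s)/[\Gamma:\Gamma_q]$ plus a matrix coefficient of $\sP(s,\rho_q)$ between vectors of norm at most $1$. This proves Theorem~\ref{thm:Poles}.

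Fix an integer $M>C+1$. For $h\in(0,1)$, take a smooth function $\phi$ with $\mathbf 1_{[0,1]}\le\phi\le\mathbf 1_{[0,1+h]}$ whose Mellin transform is $O(h^{-M}|s|^{-M})$ on $\delta-\epsilon\le\Re s\le\delta+1$. Mellin inversion and a shift of the contour give
\[
\sum_{\gamma\in\gamma_0\Gamma_q}\phi(\|\gamma\|/T)=\frac{c_\Gamma T^\delta}{[\Gamma:\Gamma_q]}+O\bigl(hT^\delta+h^{-M}T^{\delta-\epsilon/2}\bigr).
\]
The sharp count lies between these sums for $T/(1+h)$ and for $T$. Taking $h=T^{-\epsilon/(2M+2)}$ proves Theorem~\ref{thm:Main}. The same argument using only Step~2 proves Theorem~\ref{thm:LevelOne}.

\emph{Step 4: Sieving.} In this step, $p$ denotes a prime not dividing $q_0$. For square-free $q$ coprime to $q_0$, let $g(q)$ be the proportion of $\bG(\Z/q\Z)$ on which $f$ vanishes. It is multiplicative. The ring $\overline{\Q}[\bG]$ is factorial and its units are constant, so the Lang--Weil estimate gives $g(p)=r/p+O(p^{-3/2})$. We enlarge $q_0$ so that $g(p)\le\frac12$. By Theorem~\ref{thm:Main},
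\[
\#\{\gamma:\|\gamma\|\le T,\ q\mid f(\gamma)\}=g(q)c_\Gamma T^\delta+O\bigl(q^{\ell^2}T^{\delta-\eta}\bigr).
\]
The errors for $q\le D=T^{\eta/(2\ell^2+2)}$ sum to $O(T^{\delta-\eta/2})$. Let $z=D^\alpha$ with $\alpha\in(0,\frac12)$ a small constant. By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK04}, the number of $\gamma$ with $\|\gamma\|\le T$ and $p\nmid f(\gamma)$ for all $p<z$ is $\asymp T^\delta(\log T)^{-r}$. Since $\varpi$ has compact kernel, $|f(\gamma)|\le T^{O(1)}$. This gives the lower bound in Theorem~\ref{thm:Sieve}.

For the upper bound, it remains to count the $\gamma$ with $|f_i(\gamma)|<z$ for some $i$. Take a prime $p\asymp D$. Each fiber of $f_i$ occupies a proportion $O(1/p)$ of $\bG(\Z/p\Z)$. So there are $O(zT^\delta/D+zT^{\delta-\eta/2})$ such $\gamma$, which is negligible. \qed

\section{Reduction of Theorems~\ref{thm:Low} and~\ref{thm:High}}\label{sec:Reduction}
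For the rest of the paper, fix a maximal component $\cC$ and write $\cM=\cM_{s,\rho}$. Define
\[
\cN(H)=\max\Bigl\{|H|,\frac{\Lip(H)}{4C_1B}\Bigr\},
\]
so that $\sup\cN(H)\le\|H\|_\cB\ll B\sup\cN(H)$. Let $m\in\mathbb N$ satisfy $C_1\theta^m\le\frac14$. By Lemma~\ref{lem:LY},
\begin{equation}\label{eq:Cone}
|\cM^mH|\le\cM_\sigma^m\cN(H),\qquad\frac{\Lip(\cM^mH)}{4C_1B}\le\frac12\cM_\sigma^m\cN(H).
\end{equation}
Let $\cV$ be a finite set of paths of length $m$ in $\cC$, and let $\beta\in(0,1]$. These data will be chosen separately for the two theorems. Denote the summands of $\cM^mH(x)$ by $T_v(x)=\omega_s(v,x)\rho(v)^{-1}H(vx)$, and write $\hat z=z/|z|$.

\begin{definition}[Aligned]
A path $x$ is \emph{aligned} for $H$ if for all $v,v'\in\cV$ ending at the initial vertex of $x$, we have $|H(vx)|>\frac12\cN(H)(vx)$ and $|\hat T_v(x)-\hat T_{v'}(x)|\le\beta$.
\end{definition}

Suppose that $x$ is aligned and $v\in\cV$, that $vx$ and $y$ have a common prefix $w$, and that $H(y)\ne0$. Since $|\hat z-\hat z'|\le2|z-z'|/|z|$, we have
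\begin{equation}\label{eq:Direction}
|\hat H(vx)-\hat H(y)|\le16C_1B\tau(w).
\end{equation}

Given $x$ and $n\in\mathbb N$, let $\mathbb P$ be the probability measure on the paths $v=e_1\cdots e_{nm}$ in $\cC$ ending at the initial vertex of $x$, with weights proportional to $\omega_\sigma(v,x)$. Write $\mathbb E$ for the expectation, and put $x_j=e_{jm+1}\cdots e_{nm}x$.

\begin{proposition}\label{prop:Reduction}
There exists $\kappa\in(0,1)$, depending on $m$, $\cV$, and $\beta$, such that
\[
\cN(\cM^{nm}H)(x)\ll e^{nmP_\cC(\sigma)}\,\mathbb E(\kappa^J)^{1/2}\sup\cN(H),
\]
where $J$ is the number of $1\le j\le n$ such that $x_j$ is not aligned for $\cM^{(j-1)m}H$.
\end{proposition}

\begin{proof}
We claim that if $x$ is not aligned for $H$, then for some $v\in\cV$,
\begin{equation}\label{eq:Gain}
\cN(\cM^mH)(x)\le\cM_\sigma^m\cN(H)(x)-\tfrac{\beta^2}{8}\omega_\sigma(v,x)\cN(H)(vx).
\end{equation}
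By \eqref{eq:Cone}, we only need to bound $|\cM^mH(x)|$. This is immediate if $|H(vx)|\le\frac12\cN(H)(vx)$ for some $v\in\cV$. Otherwise, there are $v,v'\in\cV$ with $|\hat T_v-\hat T_{v'}|>\beta$ and $|T_v|\le|T_{v'}|$. The parallelogram law gives $|\hat T_v+\hat T_{v'}|\le2-\beta^2/4$. Hence $|T_v+T_{v'}|\le(1-\beta^2/4)|T_v|+|T_{v'}|$, and the claim follows.

Let $Z_j=\cM_\sigma^{jm}1$, which is $\asymp e^{jmP_\cC(\sigma)}$ by Lemma~\ref{lem:Pressure}. Let $G_j=\cN(\cM^{jm}H)/Z_j$. For each $x$, the numbers
\[
\pi_j(v,x)=\omega_\sigma(v,x)Z_{j-1}(vx)/Z_j(x),\qquad|v|=m,
\]
sum to $1$, and they are bounded below for $v\in\cV$. By \eqref{eq:Cone}, we have $G_j(x)\le\sum_v\pi_j(v,x)G_{j-1}(vx)$. If $x$ is not aligned for $\cM^{(j-1)m}H$, then \eqref{eq:Gain} lets us multiply one term with $v\in\cV$ by $1-\beta^2/8$. The Cauchy--Schwarz inequality now gives
\[
G_j(x)^2\le\sum_v\pi_j(v,x)G_{j-1}(vx)^2,
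\]
with an extra factor $\kappa<1$ on the right if $x$ is not aligned. We iterate from $j=n$ down to $j=1$. The product of the $\pi_j$ telescopes to $\mathbb P$.
\end{proof}

\section{Zariski density of the return trajectory subgroups}\label{sec:Return}
For a vertex $p\in\cC$, let $\Lambda_p\subset\Gamma$ be the semigroup of loops at $p$. The following is adapted from \cite{Sar22,Sar26}.

\begin{definition}[Return trajectory subgroup]
The \emph{return trajectory subgroup} $\Omega_p$ is generated by the elements $u'u^{-1}$, where $u$ and $u'$ are loops at $p$ of equal length.
\end{definition}

\begin{theorem}\label{thm:Return}
For all $p\in\cC$, the following holds:
\begin{enumerate}
\item $\langle\Lambda_p\rangle$ has finite index in $\Gamma$, and so $\Lambda_p$ acts irreducibly on $\R^d$;
\item in the arithmetic setting, $\Omega_p$ is Zariski dense in $\bG$.
\end{enumerate}
\end{theorem}

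We first record the consequence which brings us to a finite alphabet.

\begin{corollary}\label{cor:Finite}
In the arithmetic setting, there exist a finite set $U_p$ of loops at $p$, all of the same length, and a finite set $\Sigma_p$ of commutators of elements of $\langle U_pU_p^{-1}\rangle$, such that $\langle\Sigma_p\rangle$ is Zariski dense in $\bG$.
\end{corollary}

\begin{proof}
Since $\bG$ is perfect, $[\Omega_p,\Omega_p]$ is Zariski dense. By \cite[Theorem 3]{Tit72}, it has a finitely generated Zariski dense subgroup. So finitely many commutators suffice, and they involve finitely many generators $u'u^{-1}$ with $|u|=|u'|\ge1$. Appending a power of $u$ to both $u$ and $u'$ does not change $u'u^{-1}$, and in this way we make all the lengths equal.
\end{proof}

To prove the theorem, we show that $\cC$ sees all of $\Gamma$ up to bounded error. Let $\cW\subset\Gamma$ consist of the paths in $\cC$ and their inverses.

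\begin{proposition}\label{prop:Patterns}
There is a finite set $E\subset\Gamma$ such that $\Gamma=E\cW E$.
\end{proposition}

\begin{proof}
Fix $g\in\Gamma$. To each pair $(w_1,w_2)$ of paths in $\cC$, two applications of Lemma~\ref{lem:Extension} associate an element
\[
\gamma=w_1f_1gf_2w_2,\qquad f_1,f_2\in F,\qquad\|\gamma\|\asymp\|w_1\|\|g\|\|w_2\|,
\]
with constants independent of $g$. Put $u=w_1f_1$. By Lemma~\ref{lem:Aligned}, the points $w_1$, $u$, and $ug$ lie within distance $R$ of any geodesic from $1$ to $\gamma$ in $X$, where $R$ is independent of $g$.

If the map $(w_1,w_2)\mapsto\gamma$ had fibers of bounded size, then \eqref{eq:Maximal} would give $\sP(\sigma)\gg_g(\sigma-\delta)^{-2}$, contrary to Lemma~\ref{lem:SimplePole}. So some fibers are arbitrarily large. Within a fiber, the element $w_1\in\Gamma$ determines the pair up to boundedly many choices, and all these elements lie near one geodesic. Hence some fiber contains pairs $(w_1,w_2)$ and $(w_1',w_2')$ with
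\[
\dist(1,w_1')\ge\max\{\dist(1,u),\dist(1,ug)\}.
\]
Then $(1|w_1')_u$ and $(1|w_1')_{ug}$ are $O(R)$. By Lemma~\ref{lem:Tracking}(2), the path $w_1'$ has prefixes $a$ and $a'$ within distance $O_R(1)$ of $u$ and $ug$, respectively. Now $a^{-1}a'\in\cW$ and $g=(u^{-1}a)(a^{-1}a')(a'^{-1}ug)$. The outer factors lie in a finite set which does not depend on $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Return}]
Every path in $\cC$ becomes a loop at $p$ after adding a prefix and a suffix from a fixed finite set. So by Proposition~\ref{prop:Patterns}, $\Gamma$ is a finite union of sets $a\langle\Lambda_p\rangle a'$, which are cosets of conjugates of $\langle\Lambda_p\rangle$. By Neumann's lemma \cite{Neu54}, $\langle\Lambda_p\rangle$ has finite index. This proves~(1).

In the arithmetic setting, the Zariski closure of the semigroup $\Lambda_p$ is a group, so it equals $\bG$ by~(1). For $u,u'\in\Lambda_p$, the loops $uu'$ and $u'u$ have equal length, and thus $uu'u^{-1}u'^{-1}\in\Omega_p$. Hence the Zariski closure of $\Omega_p$ contains every commutator of $\bG$, which proves~(2).
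\end{proof}

\section{Proof of Theorem~\ref{thm:Low} via expansion}\label{sec:Expansion}
Here $B=1$ and $\rho=\rho_q$. Take $U_p$ and $\Sigma_p$ from Corollary~\ref{cor:Finite}. There are finitely many vertices, so we can fix $q_0$ and $\kappa_0\in(0,1)$ for which Theorem~\ref{thm:Expansion} holds with every $\Sigma_p$. Fix $k\in\mathbb N$ such that each element of each $\Sigma_p$ is a commutator of two words of length at most $k$ in the symmetric set $U_pU_p^{-1}$. Put $\beta=\kappa_0/(13k)$.

For large $m$ and each $p\in\cC$, choose a path $v_p$ in $\cC$ ending at $p$ such that $|v_pu|=m$ for $u\in U_p$. Fix $m$ so that $C_1\theta^m\le\frac14$ and $16C_1\tau(v_p)\le\beta$ for all $p$. Let $\cV=\bigcup_pv_pU_p$. None of these choices depends on $q$.

\begin{lemma}\label{lem:NeverAligned}
With these choices, no path is aligned for any $H$.
\end{lemma}

\begin{proof}
Suppose that $x$ is aligned and has initial vertex $p$. Fix $u_0\in U_p$ and let $z=\rho(v_p)^{-1}\hat H(v_pu_0x)$. By \eqref{eq:Direction} with $w=v_p$, for each $u\in U_p$, the vector $\hat T_{v_pu}(x)$ is within $\beta$ of a unimodular multiple of $\rho(u)^{-1}z$. Since $x$ is aligned, $\rho(u'u^{-1})z$ is within $3\beta$ of a unimodular multiple of $z$ for all $u,u'\in U_p$.

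For words of length at most $k$ in these elements, the same holds with $3k\beta$. The scalars cancel in a commutator. Thus $|\rho(\gamma)z-z|\le12k\beta<\kappa_0$ for all $\gamma\in\Sigma_p$, contrary to Theorem~\ref{thm:Expansion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Low}]
By Lemma~\ref{lem:NeverAligned}, we have $J=n$ in Proposition~\ref{prop:Reduction}. So $\|\cM^{nm}\|\ll(e^{mP_\cC(\sigma)}\kappa^{1/2})^n$. Since $P_\cC(\delta)=0$, this is $O(\kappa^{n/4})$ for $\sigma$ close to $\delta$. The intermediate powers are handled by \eqref{eq:Trivial}.
\end{proof}

\section{Local non-integrability and large deviations}\label{sec:LNIC}
\subsection{Local non-integrability}
We show that the bound in Lemma~\ref{lem:Paths}(3) is attained, up to a constant, around every long word. Again, finitely many loops are enough.

\begin{proposition}\label{prop:LNIC}
There exist $c_1,\tau_0\in(0,1)$ and a finite set $U$ of loops in $\cC$ with the following property. For every path $w$ in $\cC$ with $\tau(w)\le\tau_0$, there are $y,y'\in U$ based at its initial vertex and $u,u'\in U$ based at its terminal vertex such that
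\[
|\Delta(v,v';w;x,x')|\ge c_1\tau(w)
\]
whenever $v,v'$ end with $y,y'$ and $x,x'$ begin with $u,u'$, respectively.
\end{proposition}

\begin{proof}
For each $p\in\cC$, fix a nonempty loop $g_p$ at $p$. We have $\tau(g_p^k)\to0$. So along a subsequence common to all $p$, the matrices $g_p^k/\|g_p^k\|$ converge to $\zeta_p\phi_p$, where $\zeta_p$ is a unit column vector and $\phi_p$ is a unit row vector. By Theorem~\ref{thm:Return}(1), there are loops $h_{p,j}$ and $h'_{p,i}$ at $p$, for $1\le i,j\le d$, such that the $h_{p,j}\zeta_p$ form a basis of $\R^d$ and the $\phi_ph'_{p,i}$ form a basis of its dual.

Let $w$ be a path from $p$ to $p'$, and put $a_{ij}=\phi_ph'_{p,i}\,w\,h_{p',j}\zeta_{p'}$. By Lemma~\ref{lem:Paths}(1),
\[
|a_{ij}|=\lim_k\frac{\|g_p^kh'_{p,i}\,w\,h_{p',j}g_{p'}^k\|}{\|g_p^k\|\,\|g_{p'}^k\|}\asymp\|w\|.
\]
The matrix $(a_{ij})$ is $w$ multiplied on both sides by invertible matrices from a finite set. So its largest $2\times2$ minor has absolute value $\asymp\|{\wedge^2w}\|$. For its rows $i,i'$ and columns $j,j'$, we obtain
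\[
\left|\frac{a_{ij}a_{i'j'}}{a_{ij'}a_{i'j}}-1\right|\asymp\tau(w).
\]
Hence for suitable $c_1$ and $\tau_0$, if $\tau(w)\le\tau_0$, then
\[
\lim_k\bigl|\Delta\bigl(g_p^kh'_{p,i},\,g_p^kh'_{p,i'};\,w;\,h_{p',j}g_{p'}^k,\,h_{p',j'}g_{p'}^k\bigr)\bigr|\ge2c_1\tau(w).
\]
Let $y,y',u,u'$ be these four outer arguments for $k=N$. For $k\ge N$, replace the four arguments one at a time by $v,v',x,x'$. Each replacement changes $\Delta$ by a cross ratio whose middle word is $yw$, $y'w$, $wu$, or $wu'$. By Lemma~\ref{lem:Paths}, the total change is $O(\theta^N\tau(w))$. We fix $N$, independently of $w$, so that this is at most $c_1\tau(w)$.
\end{proof}

\subsection{Large deviations}
Fix $\epsilon_1>0$ less than $\tau_0$, $1/C_0$, and $\tau(1)$. Given $K\ge2$, we call a path $w$ in $\cC$ a \emph{window} if
\begin{equation}\label{eq:Window}
\epsilon_1K^{-d}\le B\tau(w)\le\epsilon_1.
\end{equation}
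Windows are the words at whose scale the frequency $b$ is felt. A long excursion into a cusp can jump over this scale, and the next proposition says that this seldom happens. We use $\mathbb P$ and $x_j$ from Section~\ref{sec:Reduction}.

\begin{proposition}\label{prop:LDP}
Let $A>0$, let $K$ be sufficiently large in terms of $A$, and let $m\le A\log K$. There exist $c,C>0$ such that the following holds. Suppose that for each $j$ and each window $w$, we are given a loop $u_j(w)\in U$ based at the terminal vertex of $w$. Let $J'$ be the number of $1\le j\le n$ such that $x_j$ begins with $wu_j(w)$ for some window $w$. Then for all $x$ and $n\ge C\log(2B)$, we have
\[
\mathbb P(J'<cn)\le2e^{-cn}.
\]
\end{proposition}

\begin{proof}
We reveal $e_1,e_2,\dots$ in order. By Lemmas~\ref{lem:Paths}(1) and~\ref{lem:Pressure}, there exists $k_0$ such that
\begin{align}
\mathbb P(e_{t+1}=e\mid e_1,\dots,e_t)&\ll\|e\|^{-\sigma},\label{eq:Upper}\\
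\mathbb P(e_{t+1}\cdots e_{t+|u|}=u\mid e_1,\dots,e_t)&\gg1,\label{eq:Lower}
\end{align}
where in \eqref{eq:Lower} we have $t\le nm-k_0$ and $u\in U$ is based at the terminal vertex of $e_t$. The constants do not depend on $K$ or $m$.

For $j\le n/2$, let $t_j$ be the least $t>jm$ with $B\tau(e_{jm+1}\cdots e_t)\le\epsilon_1$, and put $w_j=e_{jm+1}\cdots e_{t_j}$. We have $t_j\le jm+O(\log(2B))$, so $t_j\le nm-k_0$ if $C$ is large. Call $j$ \emph{good} if $\|e_{t_j}\|\le K$. In that case, $w_j$ is a window by \eqref{eq:TauLower}.

Suppose that $t_j=t_{j'}=t$ with $j<j'$. By minimality of $t_j$, Lemma~\ref{lem:Paths}(2), and \eqref{eq:TauLower}, we have
\[
\epsilon_1<B\tau(e_{jm+1}\cdots e_{t-1})\ll\theta^{j'-j}B\tau(e_{j'm+1}\cdots e_{t-1})\le\theta^{j'-j}\|e_t\|^d\epsilon_1.
\]
Hence there exists $C_2$, independent of $K$ and $m$, such that
\begin{equation}\label{eq:Multiplicity}
\#\{j:t_j=t\}\le C_2\log\|e_t\|.
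\end{equation}
So at most $C_2Y$ indices fail to be good, where $Y$ is the sum of $\log\|e_t\|$ over the $t\le nm$ with $\|e_t\|>K$. By \eqref{eq:Tail}, we have $\sum_{\|e\|>K}\|e\|^{\lambda-\sigma}\ll K^{-\lambda}$. Using \eqref{eq:Upper} and Markov's inequality, we get
\[
\mathbb P(C_2Y\ge n/4)\le e^{-\lambda n/(4C_2)}\bigl(1+O(K^{-\lambda})\bigr)^{nm}\le e^{-\lambda n/(8C_2)}.
\]
The last inequality holds for large $K$ because $m\le A\log K$.

Whether $t$ equals $t_j$ for some good $j$ is determined by $e_1,\dots,e_t$. Select such times greedily, at least $\max_{u\in U}|u|$ apart. By \eqref{eq:Multiplicity}, when $C_2Y<n/4$, at least $c'n$ times are selected, for some constant $c'>0$. At each selected time $t$, take the least $j$ with $t_j=t$, and declare a success if the next edges spell $u_j(w_j)$. Distinct successes contribute distinct indices to $J'$.

Consider the first $\lceil c'n\rceil$ trials, counting any that do not take place as successes. By \eqref{eq:Lower}, each succeeds with conditional probability at least a constant $c''>0$, given the earlier ones. By Azuma's inequality, fewer than $c'c''n/2$ succeed with probability exponentially small in $n$. Together with the bound for $Y$, this proves the proposition.
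\end{proof}

\section{Proof of Theorem~\ref{thm:High} via Dolgopyat's method}\label{sec:Dolgopyat}
Here $b_0B\le|b|\le B$, and $\rho$ is any unitary representation. For $K\ge2$, put
\[
\beta=\tfrac18c_1b_0\epsilon_1K^{-d}.
\]
By Lemma~\ref{lem:Paths}(2) and \eqref{eq:Window}, there exists $C_3$, independent of $K$, such that
\begin{equation}\label{eq:Flat}
16C_1B\tau(vw)\le C_3\theta^{|v|}\qquad\text{for all windows $w$}.
\end{equation}
Let $m\ge\max_{u\in U}|u|$ be the least integer with $C_1\theta^m\le\frac14$ and $C_3\theta^m\le\beta$. Then $m\le A\log K$ with $A$ independent of $K$. So we can fix $K$ for which Proposition~\ref{prop:LDP} applies. For each $y\in U$, choose a path of length $m$ in $\cC$ which ends with $y$, and let $\cV$ be the set of these paths.

\begin{lemma}\label{lem:Cancellation}
For every $H$ and every window $w$, there is a loop $u\in U$, based at the terminal vertex of $w$, such that no path beginning with $wu$ is aligned for $H$.
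\end{lemma}

\begin{proof}
Take $y,y',u,u'$ from Proposition~\ref{prop:LNIC}, and let $v,v'\in\cV$ end with $y,y'$. If the lemma fails, there are aligned paths $wx$ and $wx'$ such that $x$ begins with $u$ and $x'$ begins with $u'$. Put $\Delta=\Delta(v,v';w;x,x')$. By Proposition~\ref{prop:LNIC}, Lemma~\ref{lem:Paths}(3), and \eqref{eq:Window}, we have
\[
8\beta\le|b\Delta|\le1,\qquad\text{and so}\qquad|e^{ib\Delta}-1|>4\beta.
\]

Let $e^{i\psi}$ be the phase of $\omega_s(v,wx')/\omega_s(v,wx)$, and define $e^{i\psi'}$ in the same way with $v'$. Then $e^{i(\psi-\psi')}=e^{ib\Delta}$. By \eqref{eq:Direction}, \eqref{eq:Flat}, and unitarity of $\rho$,
\[
|\hat T_v(wx')-e^{i\psi}\hat T_v(wx)|\le\beta,\qquad|\hat T_{v'}(wx')-e^{i\psi'}\hat T_{v'}(wx)|\le\beta.
\]
Alignment gives $|\hat T_v-\hat T_{v'}|\le\beta$ at both $wx$ and $wx'$. These four inequalities imply $|e^{i\psi}-e^{i\psi'}|\le4\beta$, a contradiction.
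\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:High}]
Given $H$, let $u_j(w)$ be the loop which Lemma~\ref{lem:Cancellation} provides for $\cM^{(j-1)m}H$ and $w$. Then $J\ge J'$ in the notation of Propositions~\ref{prop:Reduction} and~\ref{prop:LDP}. Thus,
\[
\mathbb E(\kappa^J)\le\kappa^{cn}+2e^{-cn}\qquad\text{for all $n\ge C\log(2B)$}.
\]
For smaller $n$, we use $\mathbb E(\kappa^J)\le1$. So there exist $c',C'>0$ with $\mathbb E(\kappa^J)^{1/2}\ll B^{C'}e^{-2c'n}$ for all $n$. Choose $\epsilon>0$ such that $mP_\cC(\sigma)\le c'$ for $|\sigma-\delta|\le\epsilon$. Proposition~\ref{prop:Reduction} then gives $\|\cM^{nm}\|\ll B^{C'+1}e^{-c'n}$. The intermediate powers are handled by \eqref{eq:Trivial}.
\end{proof}

\end{document}
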